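# Deterministic MIS in $O(\log^2 n)$ rounds with small messages

Claude

*Autonomous unpublished manuscript*

**Abstract.** Faour, Ghaffari, Grunau, Kuhn and Rozhoň compute a maximal independent set (MIS) deterministically in $O(\log^2\Delta\cdot\log\log\Delta\cdot\log n)$ CONGEST rounds, which is $\tilde O(\log^3 n)$ in general. We improve this to $O(\min\{\log n,\log^2\Delta\}\cdot\log n)$. In the LOCAL model, where the best bound was $\tilde O(\log^{5/3}n)$, we obtain $O(\log^{5/3}n)$ rounds for MIS and $\tilde O(\log^{8/5}n)$ rounds for maximal matching.

## 1. Introduction

The network is an $n$-vertex graph $G=(V,E)$ with unique $O(\log n)$-bit identifiers. Vertices know a polynomial upper bound on $n$ and an upper bound $\Delta$ on the degrees. Messages have $O(\log n)$ bits in CONGEST and are unbounded in LOCAL. Local computation is free, and all algorithms are deterministic. We write $\tilde O(f)$ for $f\cdot\operatorname{polylog}f$.

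**Previous results.** To our knowledge, the best bounds were the following.

- **MIS in CONGEST:** $O(\log^2\Delta\log\log\Delta\log n)$, from the main theorem of Faour et al. [FGGKR].
- **MIS and maximal matching in LOCAL:** $O(\log^2\Delta\log n)$ [FGGKR, F]. Ghaffari and Grunau later obtained $\tilde O(\log^2n)$ [GG23] and then $\tilde O(\log^{5/3}n)$ [GG24], using large messages.
- **Maximal matching in CONGEST:** $O(\log^2\Delta\log n)$, due to Fischer [F].

For small degrees, MIS takes $O(\Delta+\log^*n)$ CONGEST rounds [BEK, BEG]. Both problems require $\Omega(\log n/\log\log n)$ rounds in general [BBHORS].

**Theorem A.** An MIS can be computed in

1. $O(\log^2 n)$ CONGEST rounds;
2. $O(\log^2\Delta\cdot\log n)$ CONGEST rounds;
3. $O(\log^{5/3}n)$ LOCAL rounds.

**Theorem B.** A maximal matching can be computed in

1. $O(\log^2 n)$ CONGEST rounds;
2. $O(\log^{8/5}n\cdot(\log\log n)^2)$ LOCAL rounds;
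3. $O(\log^{3/2}\Delta\cdot(\log\log\Delta)^2\cdot\log n)$ LOCAL rounds.

The main result, A(1), lowers the exponent of $\log n$ from $3$ to $2$. For MIS in LOCAL we only remove the $\operatorname{poly}(\log\log n)$ factor and do not lower the exponent $5/3$. For maximal matching we do lower it.

**Method and credit.** As in [FGGKR], we derandomize Luby's algorithm [Lu, ABI] by rounding a quadratic estimator. From [GG23] we take the idea of doing most of the rounding inside clusters, where every neighborhood meets few clusters. Their algorithm gathers each cluster at one vertex, which is too expensive in CONGEST. We add three ingredients.

- **A cheap rounding step (Lemma 8).** It gains a factor $\Theta(\log n)$ in integrality with $O(1)$ short aggregations per cluster. Using a different partition at each scale, a whole Luby iteration then costs $O(\log n)$ rounds.
- **Partitions with small messages (Lemmas 4 and 5).** We subsample centers as in [MPX, GGHIR], and overlap retries in the spirit of [GG23, GG24]. Our hitting-set routine reads its schedule from the letters of one fixed coloring, which avoids $\log\log n$ overheads.
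- **A faster step for matchings (Lemma 10).** It has relative loss $\varepsilon$ and takes about $\varepsilon^{-1/2}$ rounds instead of $\varepsilon^{-1}$.

**Conventions.** Logarithms are binary, and at least $1$ inside asymptotic bounds. Identifiers lie in $[0,N)$, where $N=2^L=n^{O(1)}$ is known. By enlarging $N$, we assume that $L$ exceeds a suitable constant. Constants are very large and not optimized. We write $\Gamma[v]$ for the closed neighborhood of $v$, and $x(S)=\sum_{u\in S}x_u$.

## 2. Derandomization with short messages

We consider systems of *agents*, which make choices, and *observers*, which evaluate them. Each observer *sees* some agents and knows their $O(L)$-bit identifiers. An agent may also act as its own observer. An **exchange** has two parts.

1. Each observer gives each agent it sees a vector of $\lceil L^{1/4}\rceil$ nonnegative numbers. For each coordinate, the agent learns an estimate in $[s,(1+L^{-10})s]$ of the sum $s$ of the numbers given to it.
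2. Each agent announces $O(\log L)$ bits to its observers.

All nonzero numbers that we aggregate lie between $2^{-O(L)}$ and $2^{O(L)}$. They can therefore be rounded up to $O(\log L)$-bit floating-point numbers with relative error $L^{-12}$. If each agent is the root of a tree of depth at most $L$ that reaches its observers, an exchange is one convergecast and one broadcast with messages of $O(L^{1/3})$ bits. When agents and observers are adjacent vertices, it takes $O(1)$ CONGEST rounds.

**Lemma 1.** Suppose each agent has $J\le 2^{O(L)}$ options, and each of its observers charges a nonnegative cost for each option. In $O(1+\log J/\log L)$ exchanges, each agent can announce an option whose total cost is at most $1+L^{-8}$ times the average over its options.

*Proof.* Split the remaining options into at most $\lceil L^{1/4}\rceil$ groups of nearly equal size. In one exchange the agent estimates the average cost of each group, keeps the group with the least estimate, and announces it. The average cost of the remaining options grows by a factor of at most $1+L^{-10}$. Repeat until one option remains. There are $O(L)$ repetitions, so the total factor is at most $1+L^{-8}$. ∎

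Now let each observer put nonnegative weights on pairs of distinct agents that it sees. Let $W$ be the total weight and $W_a$ the weight of the pairs containing $a$, so $\sum_aW_a=2W$. The *defect* of a coloring of the agents is the weight of the monochromatic pairs. Observers will always know the colors of the agents they see. The next lemma adapts [Li, K, BEG, GK].

**Lemma 2.**

(a) Let $2^{-O(L)}\le\delta\le1$, and suppose we have a coloring by $\ell$-bit strings with $\ell=O(L)$. In $O(1+\log(1/\delta)/\log L)$ exchanges we obtain a coloring with at most $(8\ell/\delta)^2$ colors whose defect is larger by at most $\delta W$.

(b) Let $L^{-2}\le\delta\le1/\log L$. In $O(1/\delta)$ exchanges we obtain a coloring with $O(1/\delta)$ colors and defect at most $6\delta W$.

*Proof.* (a) Take a prime $q\in[4\ell/\delta,8\ell/\delta]$. Read the color of $a$ as a polynomial $P_a$ of degree less than $\ell$ over $\mathbb F_q$. Option $t\in\mathbb F_q$ costs $a$ the weight of the pairs $\{a,b\}$ with $P_a\ne P_b$ and $P_a(t)=P_b(t)$. The average cost is at most $\delta W_a/4$, so Lemma 1 finds an option $t_a$ of cost at most $\delta W_a/2$. The new color is $(t_a,P_a(t_a))$. Every newly monochromatic pair is counted in these costs.

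(b) Apply (a) twice, starting from the identifiers. This gives $O((\log L/\delta)^2)=O(\delta^{-4})$ colors and defect at most $2\delta W$. Take a prime $q=\Theta(1/\delta)$ with $q\ge14/\delta$ and with $q^4$ at least the number of colors. Represent the colors by distinct monic polynomials of degree $4$ over $\mathbb F_q$.

For $t=0,\dots,q-1$, each undecided agent $a$ proposes $P_a(t)$. Its *conflict* is the weight of the pairs $\{a,b\}$ with $P_b\ne P_a$ in which $b$ now proposes, or has already adopted, the same value. Agent $a$ adopts its proposal if its estimated conflict is at most $\delta$ times its estimate of $W_a$.

A fixed $b$ conflicts with $a$ at most three times while proposing and at most four times afterwards. If $a$ never adopted a value, some conflict would be at most $7W_a/q\le\delta W_a/2$, which forces adoption. So every agent adopts a value, with conflict at most $2\delta W_a$. Each newly monochromatic pair is counted by an agent of the pair that adopts last. The defect thus grows by at most $4\delta W$. ∎

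Next let each agent $a$ choose $\xi_a\in\{\alpha,\beta\}$, where $-1\le\alpha<0<\beta\le1$. Each observer holds monomials $c\,\xi_a$ and $c\,\xi_a\xi_b$ in agents it sees, with $a=b$ allowed. Let $F$ be the sum of all these monomials and $\|F\|$ the sum of all $|c|$. Given a coloring, let $\operatorname{mono}(F)$ be the sum of $|c|$ over the quadratic monomials whose two agents have the same color.

**Lemma 3.** Given a coloring with $q$ colors, $q$ exchanges suffice to achieve
$$F(\xi)\le\operatorname{mono}(F)+L^{-10}\|F\|.$$
If $F$ has no squares and $7L^{-2}\le\varepsilon\le1/\log L$, then $F(\xi)\le\varepsilon\|F\|$ can be achieved in $O(1/\varepsilon)$ exchanges with no coloring given.

*Proof.* The monochromatic quadratic monomials contribute at most $\operatorname{mono}(F)$. Assign every other monomial to its agent of largest color, and process the colors in increasing order.

At the turn of $a$, its monomials sum to $(g^+-g^-)\xi_a$, where $g^+,g^-\ge0$ collect the positive and negative terms. The agent estimates both. It announces $\alpha$ if the estimate of $g^+$ is larger, and $\beta$ otherwise. Its monomials then contribute at most $L^{-10}(g^++g^-)$. Summing over the agents proves the first claim.

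For the second, weight the pairs by $|c|$ and first apply Lemma 2(b) with $\delta=\varepsilon/7$. ∎

## 3. Hitting sets and partitions

A *batch* is a group of $O(\kappa)$ simultaneous exchanges.

**Lemma 4.** There is an integer constant $c_0$ such that the following holds for all integers $\kappa\in[\log L,L]$. Let the agents have nonnegative costs of total at most $1$. Let the observers have nonnegative weights $w_v$ of total at most $1$, and let each observer of positive weight see at least $2^{c_0\kappa}$ agents.

Then in $O(\kappa)$ batches we can select a set $S$ of agents of cost at most $2^{-\kappa}$ such that the observers that see no member of $S$ have total weight at most $2^{-\kappa}$.

*Proof.* Ignore observers of weight zero. Set
$$p=2^{-21},\quad \rho=p/4,\quad \theta=\rho^3/4,\quad m=\theta^{-10},\quad c_0=8\log m,\quad h=\kappa+1,\quad K=m^{4h}.$$

Each observer $v$ picks a set $X_v$ of $K\le2^{c_0\kappa}$ agents that it sees, and puts weight $w_v$ on every pair in $X_v$. Apply Lemma 2(a) to the identifiers with $\delta=2^{-h}K^{-2}$. This takes $O(\kappa)$ exchanges. Discard the observers for which $X_v$ contains a monochromatic pair; they have total weight at most $2^{-h}$. The number of colors is $O(L^24^hK^4)\le K^5=m^{20h}$. Write each color as a word of length $20h$ over $m$ letters.

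We now run $20h$ steps. We maintain growing sets of agents $R_0,R_1,\dots$, where $R_0$ contains all agents and the others start empty. Each observer keeps a success counter $s_v$ and a failure counter $f_v$, both initially $0$, and it gradually shrinks $X_v$. After $t$ steps the invariants are
$$X_v\subseteq R_{s_v},\qquad |X_v|\ge\theta^tK,\qquad \sum_ip^{-i}\operatorname{cost}(R_i)\le2^t,\qquad \sum_vp^{-f_v}w_v\le2^t. \tag{1}$$

*Step $t+1$.* If more than a $\theta$-fraction of $X_v$ has the same letter in position $t+1$, then $v$ restricts $X_v$ to those agents and is *idle*. Otherwise $v$ is *active*.

For each $i$ and each $a\in R_i$, introduce a variable $\xi_{a,i}\in\{-\rho,1-\rho\}$, colored by the letter of $a$ in position $t+1$. Define
$$F=2^{-t}\sum_i\sum_{a\in R_i}p^{-i}\operatorname{cost}(a)\,\xi_{a,i}
+2^{-t}\sum_{v\text{ active}}p^{-f_v}w_v\Big(\frac{2}{\rho|X_v|}\sum_{a\in X_v}\xi_{a,s_v}\Big)^2 .$$
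For an active $v$, at most $\theta|X_v|^2$ ordered pairs in $X_v$ are monochromatic, including the diagonal. Hence $\operatorname{mono}(F)\le4\theta/\rho^2=\rho$, and $\|F\|=O(1)$. Lemma 3 gives $F\le2\rho$ in $m=O(1)$ batches, each containing one exchange per index $i$.

Let $S_i=\{a\in R_i:\xi_{a,i}>0\}$. An active $v$ *fails* if $|X_v\cap S_{s_v}|<\rho|X_v|/2$, in which case its squared term is at least $1$. The first sum in $F$ is at least $2^{-t}\sum_ip^{-i}\operatorname{cost}(S_i)-\rho$. Therefore
$$\sum_ip^{-i}\operatorname{cost}(S_i)+\sum_{v\text{ fails}}p^{-f_v}w_v\le3\rho\,2^t\le p\,2^t. \tag{2}$$

Add $S_i$ to $R_{i+1}$ for every $i$. Each failing observer increments $f_v$. Every other active observer replaces $X_v$ by $X_v\cap S_{s_v}$ and increments $s_v$. By (2), each sum in (1) grows by at most $2^t$. Since also $\rho/2\ge\theta$, the invariants persist.

*Conclusion.* At the end, $|X_v|\ge\theta^{20h}K=m^{2h}$. The members of $X_v$ have distinct words, and these words agree in every position at which $v$ was idle. So $v$ was active at least $2h$ times, and hence $s_v\ge h$ or $f_v\ge h$.

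Output $S=R_h$. Every observer with $s_v\ge h$ sees a member of $S$. By (1), both the cost of $S$ and the weight of the observers with $f_v\ge h$ are at most $2^{20h}p^h=2^{-h}$. Including the discarded observers, the missed weight is at most $2^{-\kappa}$. ∎

Put $c_1=c_0+1$.

**Lemma 5.** Let $\kappa\in[L^{1/4},L]$ be an integer. In $O(L^2/\kappa)$ LOCAL rounds, $V$ can be partitioned into clusters such that

- every closed neighborhood meets at most $2^{c_1\kappa}$ clusters;
- every cluster lies within distance $O(L/\kappa)$ of a leader vertex.

If $\kappa\ge\sqrt L$, the construction takes $O(L^{7/3}/\kappa)$ CONGEST rounds. Afterwards a *cluster exchange* takes $O(L/\kappa)$ CONGEST rounds. This is an exchange in which the clusters are the agents and each vertex $v$ sees the clusters meeting $\Gamma[v]$.

*Proof.* Let $D=\lfloor4L/\kappa\rfloor+1$. We maintain growing sets of centers $Z_0,\dots,Z_D$. Initially $Z_0=V$ and the others are empty.

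*Forests.* For each level $i$ we keep a forest on the pairs $(v,d)$ with $\operatorname{dist}(v,Z_i)\le d\le2i$. Its roots are the pairs $(z,0)$ with $z\in Z_i$. When a pair $(v,d)$ with $d>0$ first appears, it chooses an existing parent $(v',d-1)$ with $v'\in\Gamma[v]$ and keeps it forever.

If $(v,2i)$ exists, let $\pi_i(v)\in Z_i$ be its root. Once defined, $\pi_i(v)$ never changes. Call $(v,i)$ *crowded* if $\pi_i$ takes at least $2^{c_0\kappa}$ values on $\Gamma[v]$.

*Phases.* Every unclustered vertex $u$ has counters $s_u$ and $f_u$, initially $0$. After $t$ phases we maintain $s_u+f_u=t$, $\operatorname{dist}(u,Z_{s_u})\le2s_u$, and
$$\sum_i2^{\kappa i}|Z_i|\le2^tN,\qquad\sum_{u\text{ unclustered}}2^{\kappa f_u}\le2^tN. \tag{3}$$
Phase $t+1$ proceeds as follows.

1. Update the forests, and send the values $\pi_i(v)$ to all neighbors.
2. Consider each unclustered $u$, with $i=s_u$. If no $(v,i)$ with $v\in\Gamma[u]$ is crowded, $u$ joins the cluster named $(\pi_i(u),i)$, whose leader is $\pi_i(u)$. Otherwise $u$ picks one such crowded pair and adds $2^{\kappa f_u}/(2^tN)$ to that pair's weight for this phase.
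3. Apply Lemma 4. The agents are the pairs $(z,i)$ with $z\in Z_i$, of cost $2^{\kappa i}/(2^tN)$. The observers are the crowded pairs. Observer $(v,i)$ sees the agents $(\pi_i(v'),i)$ with $v'\in\Gamma[v]$.
4. For each selected $(z,i)$, add $z$ to $Z_{i+1}$. If the observer picked by $u$ sees a selected agent, increment $s_u$. Otherwise increment $f_u$.

If $s_u$ rises from $i$ to $i+1$, a selected center is within distance $2i+2$ of $u$. By Lemma 4, each sum in (3) grows by at most $2^\kappa\cdot2^{-\kappa}\cdot2^tN$. So the invariants persist.

Suppose $u$ is unclustered after $t$ phases. Then $Z_{s_u}\neq\emptyset$, so (3) gives $\kappa s_u\le t+L$ and $\kappa f_u\le t+L$. Thus $\kappa t\le2t+2L$, and $t\le4L/\kappa$. Hence $D$ phases cluster every vertex.

*Number of adjacent clusters.* Fix $v$ and $i$. Consider the last phase in which a vertex of $\Gamma[v]$ joins a cluster of level $i$. In that phase $(v,i)$ is not crowded. The values of $\pi_i$ never change, so $\Gamma[v]$ meets fewer than $2^{c_0\kappa}$ clusters of level $i$. The total over all levels is at most $D2^{c_0\kappa}\le2^{c_1\kappa}$.

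*Rounds.* To reach agent $(z,i)$, an observer $v$ hands its data to one $v'\in\Gamma[v]$ with $\pi_i(v')=z$. The data are then summed along the forest, one value of $d$ at a time. Announcements travel in reverse. An exchange thus has $O(D)$ stages, and in each stage an edge carries $O(1)$ messages per level. In LOCAL the total time is $O(D\cdot\kappa\cdot D)=O(L^2/\kappa)$.

In CONGEST, one stage of a batch puts $O(\kappa D)=O(L)$ messages of $O(L^{1/3})$ bits on an edge. This slows the algorithm by a factor $O(L^{1/3})$. Updating the forests one level at a time costs $O(D^3)$ rounds over all phases, which is $O(L^2/\kappa)$ for $\kappa\ge\sqrt L$. Finally, one stage of a single cluster exchange puts only $O(DL^{1/3})=O(L)$ bits on an edge, so a cluster exchange takes $O(D)$ rounds. ∎

## 4. Rounding

An instance consists of *tests*, at most two held by each vertex. A test $T$ held by $v$ has a set $S_T\subseteq\Gamma[v]$ and integer coefficients $0\le a_{T,u}\le2^{O(L)}$ for $u\in\Gamma[v]$. Write $a_T(x)=\sum_ua_{T,u}x_u$, and define
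$$U(x)=\frac12\sum_Ta_T(x),\qquad C(x)=\sum_T\sum_ua_{T,u}\,x_u\,x(S_T\setminus\{u\}),\qquad\Phi_\eta=U-\eta C .$$
A vector is *$k$-dyadic* if its entries lie in $\{0,1,\frac12,\dots,2^{-k}\}$.

**Theorem 6.** Let $x$ be $k$-dyadic with $k\le2L$, and suppose $x(S_T)\le1/8$ for all $T$. A vector $y\in\{0,1\}^V$ with $\Phi_1(y)\ge U(x)/12$ can be computed in

- (a) $O(k^2)$ CONGEST rounds, if $k\ge\log L$;
- (b) $O(L)$ CONGEST rounds, after $O(L^{11/6})$ rounds of preprocessing;
- (c) $O(L^{2/3})$ LOCAL rounds, after $O(L^{5/3})$ rounds of preprocessing.

The preprocessing depends only on the network.

We use two facts. First, if $x\ge0$ and $x(S_T)\le\lambda$ for all $T$, then $C(x)\le2\lambda U(x)$, so
$$\Phi_2(x)\ge(1-4\lambda)U(x). \tag{4}$$
Second, let $x\ge0$ and $g=-\nabla\Phi_\eta(x)$. Since $U$ is linear and $C$ is a quadratic form, both with nonnegative coefficients,
$$\Phi_\eta(x)-\Phi_\eta(x+z)=\sum_ug_uz_u+\eta C(z),\qquad\sum_u|g_u|x_u\le U(x)+2\eta C(x). \tag{5}$$
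Each vertex $u$ can learn $g_u$ exactly from the holders of the tests in $O(1)$ CONGEST rounds.

An **$\varepsilon$-step** takes $x\ge0$ and a prescribed $\eta\in[1,2]$, and returns $x'\ge0$ with
$$\Phi_\eta(x')\ge\Phi_\eta(x)-\varepsilon\,(U(x)+C(x)).$$

We compose steps using the decreasing multiplier of [FGGKR]. Let their errors $\varepsilon_1,\dots,\varepsilon_s$ sum to at most $1/4$. Put $\eta_i=1+4\sum_{l>i}\varepsilon_l$, and run step $i$ with $\eta_i$. Because $(1-\varepsilon_i)(\eta_i+4\varepsilon_i)\ge\eta_i+\varepsilon_i$, the successive vectors satisfy $\Phi_{\eta_i}(x^i)\ge(1-\varepsilon_i)\Phi_{\eta_{i-1}}(x^{i-1})$. Hence, whenever $\Phi_2(x^0)\ge0$,
$$\Phi_1(x^s)\ge\tfrac34\,\Phi_2(x^0). \tag{6}$$

**Lemma 7 (local step).** Let $\log L\le k\le2L$ and $1\le j\le k$. There is a $\frac1{8k}$-step from $j$-dyadic to $(j-1)$-dyadic vectors that takes $O(k)$ CONGEST rounds.

*Proof.* Put $z_u=\xi_ux_u$ with $\xi_u=\pm1$ if $x_u=2^{-j}$, and $z_u=0$ otherwise. By (5), the loss is a polynomial $F(\xi)$ without squares, and $\|F\|\le U(x)+3\eta C(x)\le6(U(x)+C(x))$. Apply Lemma 3 with $\varepsilon=1/(48k)$. ∎

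**Lemma 8 (cluster step).** Suppose every closed neighborhood meets at most $K$ clusters. Let $j'<j\le2L$ satisfy $2^{j-j'}\le L$ and $K2^{-j'}\le L^{-8}$. There is an $L^{-2}$-step from $j$-dyadic to $j'$-dyadic vectors that uses $O(1)$ CONGEST rounds and $O(1)$ cluster exchanges.

*Proof.* Let $\tau=2^{-j'}$ and $M=U(x)+C(x)$. Call $u$ *small* if $0<x_u<\tau$. Each small vertex will get $x'_u\in\{0,\tau\}$, and the other vertices keep their values. Small vertices satisfy $\tau\le Lx_u$, so $z=x'-x$ satisfies $|z_u|\le Lx_u$.

*Separating the clusters.* For each test $T$ and each cluster, the small vertices of $S_T$ in that cluster form a *piece* $Q$, provided there are any. Give this piece the weight $w_Q=a_T(x)$. Then
$$\sum_Qw_Q\le2KM,\qquad\sum_Qw_Q\,x(Q)\le C(x)+2U(x)\le2M, \tag{7}$$
and
$$C(z)=\sum_T\Big(a_T(z)\,z(S_T)-\sum_{u\in S_T}a_{T,u}z_u^2\Big)\le L\sum_Qw_Q|z(Q)|. \tag{8}$$
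Each term on the right of (8) depends on only one cluster.

*Short seeds.* For each piece $Q$, the holder of its test puts weight $w_Qx_ux_{u'}/x(Q)$ on each pair $\{u,u'\}\subseteq Q$. By (7), the total weight is at most $M$. Apply Lemma 2(a) with the vertices as agents and $\delta=L^{-9}$. In $O(1)$ rounds it gives a coloring $\chi$ with $L^{O(1)}$ colors and defect at most $L^{-9}M$.

View the colors as elements of a field $\mathbb F$ whose size is a power of two between $L$ and $L^{O(1)}$, and fix an order on $\mathbb F$. Each cluster will choose a seed $(\alpha,\beta)\in\mathbb F^2$. A small vertex $u$ of the cluster gets $x'_u=\tau$ exactly when $\alpha\chi(u)+\beta$ is among the first $|\mathbb F|x_u/\tau$ elements. This number is an integer.

For a uniformly random seed, $\mathbb Ez_u=0$ and $\mathbb Ez_u^2\le\tau x_u$. Vertices of different colors are independent. For two small vertices of the same color, $\mathbb Ez_uz_{u'}\le\tau x_{u'}\le Lx_ux_{u'}$. Therefore
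$$\mathbb E\sum_Qw_Q\frac{z(Q)^2}{x(Q)}\le\tau\sum_Qw_Q+2L\cdot L^{-9}M\le4L^{-8}M .$$
By Cauchy–Schwarz and (7),
$$\mathbb E\sum_Qw_Q|z(Q)|\le\sqrt{2M\cdot4L^{-8}M}\le3L^{-4}M. \tag{9}$$

*Choosing the seeds.* Define the cost of a seed of cluster $P$ as
$$G_P=\sum_{u\in P}\big(g_uz_u+L|g_u|x_u\big)+2L\sum_{Q\subseteq P}w_Q|z(Q)| .$$
Every summand is nonnegative. Moreover, every summand can be evaluated for all seeds by a vertex that sees $P$.

Let $B=L\sum_u|g_u|x_u$, which is at most $4LM$ by (5). By (5) and (8), the loss in $\Phi_\eta$ is at most $\sum_PG_P-B$. By (9), $\sum_P\mathbb EG_P\le B+6L^{-3}M$.

There are $L^{O(1)}$ seeds, so all clusters can apply Lemma 1 simultaneously in $O(1)$ cluster exchanges. The loss is then at most
$$(1+L^{-8})(B+6L^{-3}M)-B\le L^{-2}M. \qquad ∎$$

In LOCAL, a cluster can do all of its rounding at once. The following argument is essentially from [GG23].

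**Lemma 9.** Let $x$ be as in Theorem 6, and suppose we have the partition of Lemma 5. In $O(L/\kappa)$ LOCAL rounds we can compute a $(c_1+1)\kappa$-dyadic vector $x'$, supported within the support of $x$, with $U(x')\ge U(x)/2$ and $x'(S_T)\le3/16$ for all $T$.

*Proof.* Let $\tau=2^{-(c_1+1)\kappa}$, and define small vertices and pieces as above. Consider one cluster. Independently round each of its small vertices to $\tau$ with probability $x_u/\tau$, and to $0$ otherwise.

For a piece $Q$ we have $\mathbb E\,2^{x'(Q)/\tau}\le e^{x(Q)/\tau}$. By Markov's inequality, the bound
$$x'(Q)\le1.45\,x(Q)+4L\tau \tag{10}$$
fails with probability at most $2^{-4L}$. The cluster has at most $2N$ pieces, so some piece violates (10) with probability at most $2^{-2L-1}$.

The cluster's share of $U(x')$ never exceeds $2^{2L}$ times its mean. Hence some outcome satisfies (10) for all its pieces and keeps at least half of its share of $U(x)$. The leader gathers the data and picks such an outcome. Summing (10) over the clusters gives $x'(S_T)\le1.45/8+4L2^{-\kappa}\le3/16$. ∎

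**Proof of Theorem 6.**

(a) Apply Lemma 7 for $j=k,\dots,1$. By (4) and (6), $\Phi_1(y)\ge\frac38U(x)$.

(b) Let $\kappa_0=\lceil\sqrt L\rceil$ and $k_0=(c_1+1)\kappa_0$. As preprocessing, apply Lemma 5 for every $\kappa=2^i\kappa_0\le L$ with $i\ge0$. The times form a geometric series with sum $O(L^{11/6})$.

Start with $j=2L$. While $j>k_0$, apply Lemma 8 with $j'=\max\{k_0,\,j-\lfloor\log L\rfloor\}$, and then replace $j$ by $j'$. Use the partition with the largest $\kappa\le j'/(c_1+1)$. Then $K2^{-j'}\le2^{-\kappa}\le L^{-8}$, as required, and the step takes $O(L/j')$ rounds.

Apart from the last one, the values of $j'$ are spaced $\lfloor\log L\rfloor$ apart. The total time of these steps is therefore
$$O\Big(\frac L{k_0}+\frac L{\log L}\sum_{i=1}^{2L}\frac1i\Big)=O(L).$$
Finish with $k_0$ applications of Lemma 7, in $O(k_0^2)=O(L)$ rounds. The errors sum to at most $2L\cdot L^{-2}+1/8\le1/4$, so again $\Phi_1(y)\ge\frac38U(x)$.

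(c) Preprocess with $\kappa=\lceil L^{1/3}\rceil$. Apply Lemma 9, and then apply Lemma 7 a total of $(c_1+1)\kappa$ times. This takes $O(L/\kappa+\kappa^2)=O(L^{2/3})$ rounds. By (4) and (6), $\Phi_1(y)\ge\frac34\cdot\frac14\cdot\frac12U(x)\ge U(x)/12$. ∎

## 5. Proof of Theorem A

We repeat the following iteration on the graph $H$ induced by the undecided vertices. Decided vertices continue to relay messages, so the preprocessing is done only once.

Isolated vertices of $H$ join the MIS. Let $d(\cdot)$ denote degrees in $H$. Orient each edge towards the endpoint with the larger pair (degree, identifier), and let $O_u$ be the set of out-neighbors of $u$. Call a non-isolated vertex *good* if at least a third of its edges are incoming. Every other vertex has at least twice as many outgoing as incoming edges. So at least half of the edges point to good vertices, and
$$\sum_{v\text{ good}}d(v)\ge|E(H)|/2 .$$

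Let $x_u$ be the power of two in $\big(\frac1{32d(u)},\frac1{16d(u)}\big]$, and let $x_u=0$ on decided vertices. Then $x(O_u)\le1/16$. The in-neighbors of a good vertex $v$ have total value at least $1/96$. Let $A_v$ be a minimal set of them with $x(A_v)\ge1/96$. By minimality, $x(A_v)\le1/96+1/16\le1/8$.

We use two kinds of tests, which encode the estimator of [FGGKR].

- Each good $v$ holds the set $A_v$, with coefficient $d(v)$ on each member of $A_v$.
- Each undecided $u$ holds the set $O_u$, with the single coefficient $\sum_{v:\,u\in A_v}d(v)$ on $u$ itself.

Then $U(x)=\sum_{v\text{ good}}d(v)\,x(A_v)\ge|E(H)|/192$. For $y\in\{0,1\}^V$,
$$\Phi_1(y)=\sum_{v\text{ good}}d(v)\sum_{u\in A_v}y_u\big(1-y(A_v\setminus\{u\})-y(O_u)\big).$$

Compute $y$ by Theorem 6. The set $I$ of undecided vertices $u$ with $y_u=1$ and $y(O_u)=0$ is independent. The inner sum above is at most $1$, and it is positive only if $A_v$ meets $I$.

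Add $I$ to the MIS, and delete $I$ and its neighbors from $H$. This removes at least $\Phi_1(y)/2=\Omega(|E(H)|)$ edges. So $O(L)$ iterations complete the MIS.

Theorem 6(b) gives $O(L^{11/6}+L\cdot L)$ CONGEST rounds, which proves A(1). Theorem 6(c) gives $O(L^{5/3})$ LOCAL rounds, which proves A(3). For A(2), if $\Delta\ge L$, use Theorem 6(a) with $k=\lceil\log\Delta\rceil+5$. If $\Delta<L$, use the $O(\Delta+\log^*n)$-round algorithm of [BEK, BEG]. ∎

## 6. Proof of Theorem B

Subdivide every edge of $G$, and let one endpoint simulate the new vertex. This has constant overhead and lets us place variables on edges. We take $N$ large enough for the subdivided network.

Let $H$ be the subgraph of $G$ induced by the unmatched vertices, and let $E_v$ be the set of its edges at $v$. For $e=uv$ in $H$, let $b_e=d(u)+d(v)$, and let $x_e$ be the power of two in $\big(\frac1{16b_e},\frac1{8b_e}\big]$. Vertex $v$ holds the test with set $E_v$ and coefficients $b_e$. Then $x(E_v)\le1/8$ and $U(x)=\sum_eb_ex_e\ge|E(H)|/16$.

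For an integral vector $y$, the chosen edges that touch no other chosen edge form a matching of $b$-weight at least $\Phi_1(y)$. Deleting the endpoints of a matching of weight $w$ removes at least $w/2$ edges of $H$. It therefore suffices to find, $O(L)$ times, a matching of weight $\Omega(U(x))$. Theorem 6(b) now gives B(1).

For the LOCAL bounds we use the following special case of [FGGKR, Lemma 2.5].

> **Fact.** Let each node of a graph with $O(L)$-bit identifiers choose one of $r$ labels, where $r$ is a power of two. Let each edge have a nonnegative cost that depends on the labels of its ends. In $O(\log^2r+\log r\log^*N)$ LOCAL rounds one can find labels whose total cost is at most twice the expected cost of independent uniform labels.

To obtain this form, give each edge a constant utility equal to twice its expected cost, and take $\varepsilon=\mu=1/2$ in that lemma.

**Lemma 10.** Let $\log L\le k\le2L$. Let $x$ be a $k$-dyadic vector on the edges of $H$ with $x(E_v)\le3/16$ for all $v$. A matching of weight $\Omega(\sum_eb_ex_e)$ can be computed in $O(k^{3/2}\log^2k)$ LOCAL rounds.

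*Proof.* We first make two reductions.

*Reduction to bipartite graphs.* Apply Lemma 3 to $\sum_{e=uv}b_ex_e\xi_u\xi_v$ with $\xi_v=\pm1$ and $\varepsilon=1/\log L$. The edges whose ends have opposite signs carry at least a third of $\sum_eb_ex_e$. Keep only these edges.

*Reduction to unit weights, as in [F].* Let class $i$ consist of the edges with $8^i\le b_e<8^{i+1}$, and round their weights down to $8^i$. Solve the unweighted problem in all classes in parallel. Then delete each chosen edge that touches a chosen edge of a higher class. An edge touches at most two chosen edges of each lower class, and these weigh at most $2/7$ of its own weight in total. So at least $5/7$ of the chosen weight survives.

Now give all tests the coefficients $1$. By (4) and (6), it suffices to give a $\frac1{8k}$-step from $j$-dyadic to $(j-1)$-dyadic vectors that takes $O(\sqrt k\log^2k)$ rounds. As in [HKP, F], we alternate signs along trails. The new point is to spread the cuts of the trails evenly over the vertices, so that the loss is quadratic in the cut rate.

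*Trails.* Let $\sigma=2^{-j}$, and call the edges of value $\sigma$ *active*. Write the active degree of $v$ as $2t_v+o_v$ with $o_v\in\{0,1\}$. Vertex $v$ forms $t_v$ disjoint pairs of its active edges, called *transitions*. The transitions link the active edges into trails. Closed trails have even length, because the graph is bipartite.

*Cuts.* Let $r$ be the least power of two with $r\ge8\sqrt k$. On each trail with at least $r$ transitions, split the transitions into consecutive blocks of between $r$ and $2r-1$ transitions. This takes $O(r\log^*N)$ rounds by the standard repeated use of Cole–Vishkin symmetry breaking [CV].

Each block cuts one of its first $r$ transitions. Let $c_v$ be the number of cuts at $v$. Always $\sum_vc_v\le\sum_vt_v/r$. Under independent uniform choices, $\mathbb E\,c_v(c_v-1)\le t_v^2/r^2$.

The quantity $\sum_vc_v(c_v-1)$ is a sum of costs over pairs of blocks that share a vertex. One round on the graph of these pairs takes $O(r)$ rounds in $G$. Since $\log^*N=O(\log k)$, the Fact gives, in $O(r\log^2k)$ rounds, cuts with
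$$\sum_vc_v(c_v-1)\le\frac2{r^2}\sum_vt_v^2 .$$

*Signs.* The trails now fall into segments of $O(r)$ edges, where an uncut short trail counts as one segment. Let $z_e$ alternate between $\sigma$ and $-\sigma$ along each segment. Of the two alternations, each segment takes one with $\sum_eg_ez_e\le0$. Put $z_e=0$ on inactive edges. Then $x+z$ is $(j-1)$-dyadic.

The two edges of an uncut transition cancel, so $|z(E_v)|\le\sigma(o_v+2c_v)$. Using $r\ge4$, we get
$$C(z)=\sum_v\big(z(E_v)^2-\sigma^2(2t_v+o_v)\big)\le\sigma^2\sum_v\big(4c_v(c_v-1)+8c_v-2t_v\big)\le\frac{8\sigma^2}{r^2}\sum_vt_v^2 .$$
On the other hand, $C(x)\ge\sigma^2\sum_v2t_v(2t_v-1)\ge2\sigma^2\sum_vt_v^2$. By (5), the loss is at most
$$\eta C(z)\le\frac{8\,C(x)}{r^2}\le\frac{C(x)}{8k}. \qquad ∎$$

For B(2), compute the partition of Lemma 5 with $\kappa=\lceil L^{2/5}\rceil$, in $O(L^{8/5})$ rounds. In each of the $O(L)$ iterations, apply Lemma 9 and then Lemma 10 with $k=(c_1+1)\kappa$. An iteration takes $O(L^{3/5}\log^2L)$ rounds.

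For B(3), if $\Delta\ge L$, apply Lemma 10 directly in each iteration with $k=\lceil\log\Delta\rceil+5$. If $\Delta<L$, run the $O(\Delta+\log^*n)$-round MIS algorithm on the line graph. ∎
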